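\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\tL}{\widetilde L}
\newcommand{\bL}{\overline\Lambda}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nm}{Nm}
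\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Elliptic curves of stable positive rank]{Elliptic curves of stable positive rank\\ in solvable and symmetric extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an extension $L/K$ of number fields, we look for elliptic curves $E/K$ such that $E(K)$ is infinite and $E(L)=E(K)$. We construct infinitely many such curves when $L/K$ is solvable and has no ramification index divisible by $3$, when $L/K$ is any Galois $p$-extension, and when $L/K$ has degree $n$, Galois group $S_n$ or $A_n$, and cube-free discriminant. The base field $K$ is arbitrary.

The proof is a descent by $3$-isogeny. A semistability argument for lattices lets us kill the Selmer groups that measure rank growth while keeping a rational point, even when the two are congruent modulo $3$. We then find curves with the required bad reduction using quadratic Fourier analysis.
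\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be a finite extension of number fields. Is there an elliptic curve over $K$ whose rank is positive and does not grow in $L$? The question comes from work of Denef \cite{Denef}, Poonen \cite{Poonen} and Shlapentokh \cite{Shl}, which shows that such a curve makes $\OO_K$ diophantine in $\OO_L$. Mazur and Rubin \cite{MR10} answered it for cyclic extensions of prime degree, assuming that Tate--Shafarevich groups are finite. Unconditionally, Koymans and Pagano \cite{KP} treated $K(i)/K$ when $K$ has at least $32$ real places. Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} treated all quadratic extensions, with abelian varieties in place of elliptic curves, and Zywina \cite{Zyw} then did so with elliptic curves.

Quadratic extensions are enough for Hilbert's tenth problem, because diophantine definitions can be composed. The question itself does not reduce to them: the steps of a tower produce different curves over different fields. In this paper, we answer it for large classes of extensions of arbitrary degree, over every base field.

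\subsection{Stable curves}

We say that $L/K$ \emph{admits stable curves} if there are infinitely many elliptic curves $E/K$, with distinct $j$-invariants, such that $E(K)$ is infinite and $E(L)=E(K)$.

\begin{theorem}\label{thm:solvable}
Let $L/K$ be a solvable Galois extension of number fields. If no ramification index of $L/K$ is divisible by $3$, or if $[L:K]$ is odd, then $L/K$ admits stable curves.
\end{theorem}

This includes every Galois $p$-extension, for every prime $p$, and every layer of the Hilbert class field tower of $K$. The method also reaches extensions that are far from solvable.

\begin{theorem}\label{thm:Sn}
Let $L/K$ be an extension of degree $n$ whose Galois closure has group $S_n$ or $A_n$. If the relative discriminant of $L/K$ is cube-free, then $L/K$ admits stable curves.
\end{theorem}

Both results are cases of the next one. Recall that a finite group is \emph{$3$-solvable} if it has a series of normal subgroups in which each factor is abelian or of order prime to $3$.

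\begin{theorem}\label{thm:main}
Let $L/K$ be an extension of number fields, let $\tL$ be the Galois closure of $L(\zeta_3)$ over $K$, and let $G=\Gal(\tL/K)$. Assume that either
\begin{enumerate}
\item[(i)] $G$ is $3$-solvable, or
\item[(ii)] some subgroup of $G$ with cyclic Sylow $3$-subgroups acts transitively on the $K$-embeddings of $L$ in $\tL$.
\end{enumerate}
Assume also:
\begin{enumerate}
\item[(R)] if $w\mid v$ are finite places of $\tL$ and $K$ with ramification index divisible by $3$, then some element of $K_v$ is not a square in $\tL_w$.
\end{enumerate}
Then $L/K$ admits stable curves.
\end{theorem}

For example, the hypotheses hold for every Galois extension of degree prime to $3$. We do not settle the question for all $L/K$, since our proof needs both the condition on $G$ and condition (R). We also do not determine the exact rank of our curves.

\subsection{Separating the trivial representation}

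The growth $\rk E(L)-\rk E(K)$ is the rank of an abelian variety $E\otimes\Lambda$ over $K$, where $\Lambda$ is any lattice in a certain representation $V$ of $G$ \cite{MRS}. As in \cite{SW}, we take $E$ to have a $3$-isogeny, descend along the isogenies that it induces, and arrange that their Selmer ratios equal $1$. We choose the bad primes of $E$ so that the Selmer groups become the kernel and cokernel of a square matrix over $\F_3[G]$. A rational point on $E$ forces this matrix to be singular on the trivial representation, whereas we need it to be invertible on $\Lambda$. When $3$ divides $\#G$, these demands appear to conflict, because $\Lambda/3\Lambda$ may have trivial composition factors.

We resolve the conflict using primes of multiplicative reduction with non-trivial Frobenius and highly divisible Tamagawa number. The local condition at such a prime depends on $\Lambda$, and not only on $\Lambda/3\Lambda$. We choose $\Lambda$ to minimize a weighted sum of indices, in the spirit of Langton's semistable reduction \cite{Lan} and Smith's favored twists \cite{Smith}. A theorem on non-commutative rank then produces the matrix.

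\subsection{Finding the curves}

Like \cite{KP,ABHS,Zyw}, we use additive combinatorics to control the remaining bad primes in a family of curves with a marked point. Most of these primes are made \emph{silent}, as in \cite{MR18,ABHS}, meaning that their local cohomology vanishes. The discriminant of our family involves one quadratic form and three linear forms in two variables, and their prime factors must satisfy non-abelian Chebotarev conditions. This resembles the problems studied over $\Q$ by Fouvry--Iwaniec \cite{FI} and Green--Sawhney \cite{GS}. Two features make it tractable over any $K$. First, products of a few primes are acceptable, so we need only bilinear estimates. Second, the family has an extra parameter, and averaging over it (compare \cite{SS}) reduces the problem to a bound for a $U^3$ norm.

\subsection{Outline}

Section \ref{sec:lattices} constructs the lattice and the matrix. Section \ref{sec:selmer} turns them into local conditions on $E$ that prevent rank growth. Section \ref{sec:primes} contains the analytic argument. In Section \ref{sec:proof}, we check that the local conditions are compatible with class field theory, and prove the three theorems.

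\section{Lattices and matrices}\label{sec:lattices}

Let $G$ be a finite group, and let $V\ne0$ be a finite-dimensional $\Q$-representation of $G$ with $V^G=0$. We assume that either
\begin{enumerate}
\item[(i)] $G$ is $3$-solvable, or
\item[(ii)] $V^H=0$ for some subgroup $H$ with cyclic Sylow $3$-subgroups.
\end{enumerate}
The result that we need later is Proposition \ref{prop:matrix}.

\subsection{Optimal lattices}

By a \emph{lattice} we mean a $G$-stable $\Z_{(3)}$-lattice $\Lambda$ of full rank in $V$, and we write $\bL=\Lambda/3\Lambda$. Using an invariant inner product, we view the dual $\Lambda^*$ as a lattice in $V$. For a subgroup $H$, let $e_H\in\Q[G]$ be the average of its elements, and put $e_g=e_{\langle g\rangle}$.

\begin{definition}
For $g\in G$, set
\[C_g(\Lambda)=\Lambda^g/3\Lambda^g,\qquad Q_g(\Lambda)=e_g\Lambda/3e_g\Lambda,\qquad f_g(\Lambda)=\mathrm{length}(e_g\Lambda/\Lambda^g).\]
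Given a \emph{weight} $w\colon G\to\Z_{>0}$, a lattice is \emph{optimal} if it minimizes $f=\sum_g w(g)f_g$.
\end{definition}

Thus $C_g(\Lambda)$ is a subspace of $\bL$, and $Q_g(\Lambda)$ is a quotient of $\bL$ of the same dimension. Since $(\Lambda^*)^g$ is dual to $e_g\Lambda$, and $e_g\Lambda^*$ is dual to $\Lambda^g$, we have
\begin{equation}\label{eq:dual}
C_g(\Lambda^*)=Q_g(\Lambda)^*,\qquad f_g(\Lambda^*)=f_g(\Lambda).
\end{equation}
Optimal lattices exist, because $f$ takes values in $\Z_{\ge0}$, and their duals are optimal.

\begin{lemma}\label{lem:weight}
There is a weight for which every optimal lattice satisfies $\bigcap_{g\in G}C_g(\Lambda)=0$.
\end{lemma}

\begin{proof}
Let $x$ lie in the intersection; in particular, $x$ is fixed by $G$. In case (ii), any weight will do. Indeed, let $\langle g\rangle$ be a Sylow $3$-subgroup of $H$, and lift $x$ to $y\in\Lambda^g$. Then $\sum_{h\in H/\langle g\rangle}hy$ lies in $V^H=0$ and reduces to $[H:\langle g\rangle]x$. Hence $x=0$.

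In case (i), let $1=G_0\subset\dots\subset G_s=G$ be a series as in the definition of $3$-solvability, and put $F_i=\sum_{g\in G_i}f_g$. Choose a lattice minimizing $(F_1,\dots,F_s)$ in the lexicographic order, and an integer $B$ exceeding all of its $F_i$. Take $f=\sum_iB^{s-i}F_i$. Then every optimal lattice $\Lambda$ is a lexicographic minimizer.

We show by induction that $\Lambda$ is stable under $e_{G_i}$ and that $e_{G_i}x=x$. For $i=s$, this gives $x=0$. Assume the claim for $i-1$, and write $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\Lambda_1=\Lambda^{G_{i-1}}$. Replacing $\Lambda_1$ by another lattice in $V^{G_{i-1}}$ does not affect $F_1,\dots,F_{i-1}$, so $\Lambda_1$ minimizes $F_i$ among such lattices.

If $G_i/G_{i-1}$ has order prime to $3$, the claim for $i$ is immediate. If it is abelian, then the idempotents $e_g$ with $g\in G_i$ commute on $V^{G_{i-1}}$ and are permuted by conjugation. So some lattice in $V^{G_{i-1}}$ is stable under all of them, and the minimum of $F_i$ is $0$. Hence $\Lambda_1$ is stable under these $e_g$. Each of them fixes $x$, which lifts to $\Lambda_1^g$. Their product acts on $\Lambda_1$ as $e_{G_i}$, and the claim follows.
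\end{proof}

\subsection{The matrix}

Let $\epsilon\colon\F_3[G]\to\F_3$ be the augmentation. Given $g_1,\dots,g_n\in G$, a matrix $A\in\Mat_n(\F_3[G])$ acts on $\bL^n$, and so induces a map
\[A_\Lambda\colon\bigoplus_{j=1}^nC_{g_j}(\Lambda)\longrightarrow\bigoplus_{i=1}^nQ_{g_i}(\Lambda).\]

\begin{proposition}\label{prop:matrix}
There are a lattice $\Lambda$, a list $g_1,\dots,g_n$ containing each element of $G$ at least four times, and a matrix $A\in\Mat_n(\F_3[G])$, such that $A_\Lambda$ and $A_{\Lambda^*}$ are invertible and
\begin{equation}\label{eq:singular}
\sum_{i=1}^n\epsilon(A_{ij})=0\quad\text{for every }j.
\end{equation}
\end{proposition}

We use the following criterion from the theory of non-commutative rank.

\begin{theorem}[\cite{FR,IQS}]\label{thm:ncrank}
Let $\mathcal A$ be a vector space of linear maps $X\to Y$, where $X$ and $Y$ are $\F_3$-vector spaces of the same finite dimension. Suppose that $\dim\mathcal A(W)\ge\dim W$ for every subspace $W\subset X$. Then $\mathcal A\otimes\Mat_m(\overline\F_3)$ contains an invertible element for some $m$.
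\end{theorem}

(The hypothesis persists over $\overline\F_3$: there is a unique largest subspace maximizing $\dim W-\dim\mathcal A(W)$, and it is therefore defined over $\F_3$.)

\begin{proof}[Proof of Proposition \ref{prop:matrix}]
Multiply the weight from Lemma \ref{lem:weight} by $4\dim V$, and let $g_1,\dots,g_n$ list each $g$ exactly $w(g)$ times. Let $\mathcal A$ be the space of matrices with $\sum_j\epsilon(A_{ij})=0$ for every $i$. We claim that, for any optimal $\Lambda$, the maps $A_\Lambda$ with $A\in\mathcal A$ satisfy the hypothesis of Theorem \ref{thm:ncrank}.

Let $W\subset\bigoplus_jC_{g_j}(\Lambda)$. Let $M\subset\bL$ be the span of the elements $\sum_ja_jx_j$, where $(x_j)\in W$ and $a_j\in\F_3[G]$ satisfy $\sum_j\epsilon(a_j)=0$. Then $M$ is a $G$-submodule, and $\mathcal A(W)=\bigoplus_iQ_{g_i}(M)$, where $Q_g(M)$ is the image of $M$ in $Q_g(\Lambda)$. Write $M=\Lambda'/3\Lambda$. Since $Q_g(M)=e_g\Lambda'/3e_g\Lambda$ and $M\cap C_g(\Lambda)=(\Lambda')^g/3\Lambda^g$, we have
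\[\dim Q_g(M)-\dim(M\cap C_g(\Lambda))=f_g(\Lambda')-f_g(\Lambda).\]
The components of an element of $W$ are all congruent modulo $M$. Their common class lies in the intersection $I$ of the images of the $C_g(\Lambda)$ in $\bL/M$. Hence $\dim W\le\dim I+\sum_j\dim(M\cap C_{g_j}(\Lambda))$, and so
\[\dim\mathcal A(W)-\dim W\ge f(\Lambda')-f(\Lambda)-\dim I.\]
If $\Lambda'$ is not optimal, then $f(\Lambda')-f(\Lambda)\ge\dim V$, and we are done. If $\Lambda'$ is optimal, note that multiplication by $3$ embeds $\Lambda/\Lambda'$ in $\Lambda'/3\Lambda'$ and carries $I$ into $\bigcap_gC_g(\Lambda')=0$. This proves the claim.

Fix an optimal $\Lambda$, and apply Theorem \ref{thm:ncrank} to $\Lambda$ and to $\Lambda^*$. After passing to a common multiple of the two values of $m$, invertibility for $\Lambda$ and for $\Lambda^*$ define non-empty Zariski open subsets of $\mathcal A\otimes\Mat_m(\overline\F_3)$. They share a point over some $\F_{3^l}$. Restricting scalars to $\F_3$ gives an element of $\mathcal A\otimes\Mat_{ml}(\F_3)$. This is a matrix over $\F_3[G]$, for the list repeated $ml$ times, which is invertible for both lattices and whose row sums have augmentation zero. Finally, transpose it and apply $g\mapsto g^{-1}$ to its entries. By \eqref{eq:dual}, the result has the required properties.
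\end{proof}

\section{Selmer groups}\label{sec:selmer}

From now on, $L/K$ is as in Theorem \ref{thm:main}. If $L=K$, we replace $L$ by a quadratic extension of $K$. Let $V$ be the quotient of $\Q[G/\Gal(\tL/L)]$ by its invariant line. Then Section \ref{sec:lattices} applies. Fix $\Lambda$, $g_1,\dots,g_n$ and $A$ as in Proposition \ref{prop:matrix}, numbered so that $g_1=g_2=1$. The aim of this section is Proposition \ref{prop:criterion}.

\subsection{Set-up}\label{subsec:setup}

Let $S_1$ be the set of primes of $K$ that divide $6$, have norm at most $7$, or ramify in $\tL$. Let $T\subset S_1$ consist of those whose ramification index in $\tL$ is divisible by $3$. Fix two primes $v_1,v_2\notin S_1$ that split completely in $\tL$ and have different residue characteristics. By (R), there is a totally positive $q\in\OO_K$ such that
\begin{itemize}
\item for $v\in T$, the element $q$ is not a square in the completion of $\tL$ above $v$;
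\item for $v\in(S_1\setminus T)\cup\{v_1,v_2\}$, the element $q$ is a unit, and $K_v(\sqrt q)$ is the unramified quadratic extension of $K_v$.
\end{itemize}
Put $K'=K(\sqrt q)$ and $\Omega=\tL K'$, so that $\Gal(\Omega/K)=G\times\{\pm1\}$. Let $S_0$ consist of $S_1$, $v_1$, $v_2$ and the primes ramified in $K'$. Let $\chi$ be the quadratic character of $K'/K$, and $\omega$ the mod $3$ cyclotomic character. For a finite $\F_3[G]$-module $M$, write $M_\chi=M\otimes\chi$.

Call a prime $v$ \emph{silent} if $q$ is not a square in the completion of $\tL$ above $v$. All primes in $T$ are silent, as are $v_1$, $v_2$ and the primes ramified in $K'$. At a silent prime, $H^0(K_v,M_\chi)$ vanishes, and so does $H^2(K_v,M_\chi)$ by duality. If moreover $v\nmid3$, then $H^1(K_v,M_\chi)=0$.

\subsection{Realizing the matrix}

For a finite set $\Sigma$ of primes outside $S_0$, let $\Sel_\Sigma(M)\subset H^1(K,M_\chi)$ be the group of classes that are trivial at $T$ and unramified outside $T\cup\Sigma$. Define $U_\Sigma\subset H^1(\tL,\F_3(\chi))$ by the same conditions at the primes of $\tL$. Then restriction gives
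\begin{equation}\label{eq:res}
\Sel_\Sigma(M)=(U_\Sigma\otimes M)^G.
\end{equation}
Indeed, $M_\chi$ has no non-zero invariants over $\tL$, nor over its completions above $T$, and the ramification indices outside $T$ are prime to $3$.

A \emph{column prime of type} $g\in G$ is a prime $p\notin S_0$, not dividing $q$, whose Frobenius in $\Gal(\Omega/K)$ is $(g,\omega(g))$. Whenever we specify a Frobenius element, we fix a place above $p$ that realizes it. Over $K_p$, we have $M_\chi\simeq M\otimes\mu_3$. We call the image of a class in $H^1(K_p,M_\chi)/H^1_{\mathrm{ur}}\simeq M^g$ its \emph{ramification}.

Choose distinct column primes as follows:
\begin{itemize}
\item a set $\Sigma_\infty$ containing, for each infinite place $v$, one prime whose type generates the decomposition group of $v$ in $G$;
\item a set $\Sigma_0$ of $k$ primes of type $1$, such that every non-zero class in $H^1(\tL,\F_3(\chi))$ unramified outside $S_0$ is non-trivial at some prime above $\Sigma_0$;
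\item primes $p_1,\dots,p_n$ of types $g_1,\dots,g_n$.
\end{itemize}
These exist by Chebotarev's theorem, since the classes in the second item form a finite group that restricts injectively to $\Omega$. Let $\Sigma$ be the set of all these primes, and put $U=U_\Sigma$. Extend our list by $g_{n+1}=\dots=g_{n+k}=1$, and extend $A$ by a $k\times k$ identity block.

\begin{lemma}\label{lem:U}
There is an isomorphism $U\simeq\bigoplus_{j=1}^{n+k}\F_3[G/\langle g_j\rangle]$ such that, in the resulting decomposition $\Sel_\Sigma(M)\simeq\bigoplus_jM^{g_j}$, the $j$-th component is the ramification at $p_j$ for each $j\le n$.
\end{lemma}

\begin{proof}
Let $\Sigma'=\Sigma_\infty\cup\Sigma_0$. By the choice of $\Sigma_0$, the dual Selmer groups of $\Sel_{\Sigma'}(M)$ and $\Sel_\Sigma(M)$ vanish for every $M$. In the Greenberg--Wiles formula \cite[8.7.9]{NSW}, a column prime of type $g$ contributes $\dim M^g$. The primes in $\Sigma_\infty$ cancel the infinite places, and all other terms are zero. Hence
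\begin{equation}\label{eq:GW}
\dim\Sel_{\Sigma'}(M)=k\dim M,\qquad\dim\Sel_\Sigma(M)=\sum_{j=1}^{n+k}\dim M^{g_j}.
\end{equation}
Taking $M$ simple in \eqref{eq:res}, we see that $U_{\Sigma'}$ has the same socle as the injective module $\F_3[G]^k$, and so embeds in it. Taking $M=\F_3[G]$ shows that they have the same dimension. Thus $U_{\Sigma'}\simeq\F_3[G]^k$. Ramification above the $p_j$ embeds $U/U_{\Sigma'}$ in $\bigoplus_{j\le n}\F_3[G/\langle g_j\rangle]$, and this map is onto by \eqref{eq:GW}. The extension splits because $U_{\Sigma'}$ is injective.
\end{proof}

Let $F/\Omega$ be the abelian extension cut out by $U$, so that $\Gal(F/\Omega)=U^*$. The central element $-1\in\Gal(\Omega/K)$ acts on $U^*$ as $-1$. So the centralizer of an involution lifting it is a complement to $U^*$, and
\[\Gal(F/K)=U^*\rtimes(G\times\{\pm1\}),\qquad\Gal(F/K')=U^*\rtimes G.\]
Each $\xi\in\Sel_\Sigma(M)$ is represented by a cocycle on $\Gal(F/K)$ that vanishes on this involution, and hence on its centralizer. The value of this cocycle at $(\lambda,g)\in U^*\rtimes G$ is $(\lambda\otimes1)\xi\in M$.

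For $i\le n+k$, define $\lambda_i\in U^*$ as follows: on the $j$-th summand of $U$, it sends a coset to its coefficient in the image of $A_{ij}$ in $\F_3[G/\langle g_j\rangle]$. Put $\sigma_i=(\lambda_i,g_i)\in\Gal(F/K')$. If $\xi$ has components $x_j\in M^{g_j}$, then
\begin{equation}\label{eq:eval}
\xi(\sigma_i)=\sum_jA_{ij}x_j.
\end{equation}
Taking $M=\F_3$ and using \eqref{eq:singular}, we find that
\begin{equation}\label{eq:lambda}
\lambda_1+\dots+\lambda_n\text{ vanishes on }U^G.
\end{equation}

\subsection{A criterion for rank stability}

An isogeny over a local field is a \emph{Tate isogeny of depth} $e$ if it is isomorphic to the map $\Gm/\tau^{3\Z}\to\Gm/\tau^\Z$ induced by the identity of $\Gm$, where $\tau$ has valuation $e>0$. At a prime of $K$ unramified in $\tL$, call such an isogeny \emph{deep} if $e$ is divisible by the $3$-part of the order of Frobenius in $G$.

\begin{proposition}\label{prop:criterion}
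Let $\ell_1,\dots,\ell_{n+k}\notin S_0\cup\Sigma$ be distinct primes with Frobenius elements $\sigma_1,\dots,\sigma_{n+k}$ in $\Gal(F/K)$. Let $\phi\colon E\to E'$ be an isogeny of elliptic curves over $K$ with kernel $\F_3(\chi)$. Suppose that
\begin{enumerate}
\item[(a)] at each $v\in T$ above $3$, $\phi$ becomes a Tate isogeny over $K_v(\sqrt q)$;
\item[(b)] at each $\ell_i$, $\phi$ is a deep Tate isogeny;
\item[(c)] at each $p\in\Sigma$, the dual $\widehat\phi$ is a deep Tate isogeny;
\item[(d)] every other prime is either silent and prime to $3$, or is a prime of good reduction at which $\phi$ is \'etale.
\end{enumerate}
Then $\rk E(L)=\rk E(K)$.
\end{proposition}

\begin{proof}
Choose a $\Z[G]$-lattice whose localization is $\Lambda$, and denote it by $\Lambda$ too. The abelian variety $E\otimes\Lambda$ of \cite{MRS} has group of $K$-points $(E(\tL)\otimes\Lambda)^G$, whose rank is $\rk E(L)-\rk E(K)$. The isogeny $\phi\otimes\Lambda$ has kernel $M_\chi$, where $M=\bL$, and its dual is $\widehat\phi\otimes\Lambda^*$. We compute its local Kummer images. There is nothing to compute at infinite places, or at silent primes not above $3$.

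In case (a), $\phi\otimes\Lambda$ is surjective on points over the completion $\Omega_w$. Also $H^1(\Omega_w/K_v,M_\chi)=0$, since $\Gal(\Omega_w/\tL_w)$ acts as $-1$. So the image is zero.

Let $v\notin T$ be a prime of good reduction at which $\phi$ is \'etale. There is a totally ramified extension of $K_v$, of degree prime to $3$, over which $\Lambda$ is unramified. Over this extension, $\phi\otimes\Lambda$ is an \'etale isogeny of abelian schemes, so its Kummer image is the unramified subgroup. As the degree is prime to $3$, the same holds over $K_v$.

In case (b), write $\ell=\ell_i$ and $g=g_i$. The Kummer map is the connecting map of
\[0\to\Lambda\xrightarrow{\ \tau\ }\overline K_\ell^\times\otimes\Lambda\to E'(\overline K_\ell)\otimes\Lambda\to0,\]
followed by reduction modulo $3$. We have $H^1(K_\ell,\Lambda)=H^1(\langle g\rangle,\Lambda)=(\Lambda\cap\ker e_g)/(g-1)\Lambda$. Since $\Lambda$ is unramified, the valuation identifies $H^1(K_\ell,\overline K_\ell^\times\otimes\Lambda)$ with the same group, and the map between the two is multiplication by the depth. This kills the $3$-part. So the Kummer image consists of the unramified classes whose value at Frobenius maps to zero in $Q_g(\Lambda)$.

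In case (c), apply the last computation to $\widehat\phi\otimes\Lambda^*$. By local duality and \eqref{eq:dual}, the Kummer image of $\phi\otimes\Lambda$ at a column prime of type $g$ consists of the classes with ramification in $C_g(\Lambda)$. This is no condition when $g$ has order prime to $3$, and in particular at $\Sigma_\infty\cup\Sigma_0$.

By Lemma \ref{lem:U} and \eqref{eq:eval}, it follows that $\Sel(\phi\otimes\Lambda)=\ker A_\Lambda=0$. The terms of the Greenberg--Wiles formula for this Selmer group add up to $\sum_j\dim C_{g_j}(\Lambda)-\sum_i\dim Q_{g_i}(\Lambda)=0$, so $\Sel(\widehat\phi\otimes\Lambda^*)=0$ as well. Exchanging $\Lambda$ and $\Lambda^*$ gives $\Sel(\widehat\phi\otimes\Lambda)=0$. Hence $(E\otimes\Lambda)(K)$ is $3$-divisible, and so has rank $0$.
\end{proof}

\section{Controlling the bad primes}\label{sec:primes}

For $\delta\in K'$ and $c\in K$, put
\begin{equation}\label{eq:abD}
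a=\delta+\bar\delta+c,\qquad b=\delta\bar\delta c,\qquad D=a^3-27b,
\end{equation}
where the bar is conjugation over $K$. Our curves will have discriminant $b^3D$, up to a quadratic twist. In this section, we control the prime factors of $\delta$, $c$ and $D$.

Let $S\supset S_0\cup\Sigma$ be a finite set of primes. Let $K_1$ be $K$ or $K'$, and let $K_2/K_1$ be Galois. For $z_S=(z_v)\in\prod_{v\in S}(K_1\otimes_KK_v)^\times$, let $[z_S,K_2/K_1]\in\Gal(K_2/K_1)^{\mathrm{ab}}$ be the product of the local Artin symbols, normalized to send uniformizers to Frobenius elements.

\begin{theorem}\label{thm:analytic}
For $v\in S$, let $\delta_v\in(K'\otimes K_v)^\times$ and $c_v\in K_v^\times$ satisfy $\delta_v\ne\bar\delta_v$ and $D_v\ne0$. Suppose that
\begin{equation}\label{eq:rec}
[c_S,\tL/K]=1,\qquad[D_S,\tL/K]=1,\qquad[\delta_S,F/K']\,\sigma_1\sigma_2=1.
\end{equation}
Then there are $S$-integers $\delta\in K'$ and $c\in K$, arbitrarily close to $\delta_v$ and $c_v$ for $v\in S$, such that
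\begin{itemize}
\item every prime outside $S$ that divides $cD$ is silent, and
\item $\delta\OO_{K',S}$ is the product of two primes of absolute degree one, with distinct and arbitrarily large norms, and with Frobenius elements $\sigma_1$ and $\sigma_2$ in $\Gal(F/K')$.
\end{itemize}
\end{theorem}

\subsection{Set-up}

Write $\delta=X+r\sqrt q$, and introduce a parameter $x\in K$ by setting $c=X+3xr$. Expanding \eqref{eq:abD} gives
\begin{equation}\label{eq:factor}
D=27r^2u,\qquad\text{where }u=(3x^2+q)X+(x^3+3qx)r.
\end{equation}
For fixed $x$, each of $r$, $c$ and $u$ is a $K$-linear form in $\delta$. We write $r(\delta)$, $c_x(\delta)$ and $u_x(\delta)$. The forms $c_x$ and $u_x$ have determinant $-8x^3$.

The given local points determine $x_v$, $r_v$ and $u_v$. After multiplying $q$ by the square of an $S$-integer, we may assume that each $r_v$ is close to $1$. Then $r_S$, $c_S$ and $u_S$ all have trivial symbol for $\tL/K$.

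We may enlarge $S$ freely. Indeed, at a new prime we take $x=r=1$ and choose $X$ outside at most four residue classes, so that $\delta$, $c$ and $u$ are units. Hence we may assume that $q$ is an $S$-unit, and that $K$ and $K'$ have trivial narrow $S$-class groups.

Let $\sigma=(1,-1)\in\Gal(\Omega/K)$. Primes with Frobenius $\sigma$ are silent. At a large prime of this kind, there is a local point at which any chosen one of $r,c,u$ has valuation $1$, while the other two and $\delta$ are units. Adding at most three such primes to $S$, we may assume that
\begin{equation}\label{eq:sigma}
[r_S,\Omega/K]=[c_S,\Omega/K]=[u_S,\Omega/K]=\sigma.
\end{equation}

Let $d=[K:\Q]$, and fix $\Z$-bases of $\OO_K$ and $\OO_{K'}$; the first is $e_1,\dots,e_d$. A \emph{box} is a product of intervals in these coordinates, and $|\cdot|$ is the sup norm. All of our variables will have bounded denominators, which we clear without comment. Let $N$ be large, and put
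\[\LL=\log N,\qquad Z_j=\exp(\LL^{j/100})\quad(1\le j\le8).\]
Implied constants may depend on all the fixed data. We write $e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\Z$.

\subsection{Prime elements}

Let $K_2/K_1$ be $\Omega/K$ or $F/K'$. A \emph{type} is a pair $(\WW,\rho)$, where $\rho\in\Gal(K_2/K_1)$ and $\WW$ is a coset of a compact open subgroup of $\prod_{v\in S}(K_1\otimes K_v)^\times$, on which $[\,\cdot\,,K_2/K_1]\rho=1$. A \emph{prime element} of this type is a totally positive $t\in K_1\cap\WW$ such that $t\OO_{K_1,S}$ is a prime of absolute degree one with Frobenius $\rho$. For a set $\VV$ defined by congruence conditions, let $\mu(\VV)$ be its probability under Haar measure on $\WW\times\prod_{v\notin S}\OO_{K_1,v}^\times$.

The next lemma is a version of Mitsui's prime number theorem \cite{Mit}. We avoid exceptional zeros by choosing $N$, as in \cite{Mai}.

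\begin{lemma}\label{lem:PNT}
There is an unbounded set of $N$ for which the following holds. Fix a type, and a compact box $\BB$ of totally positive invertible elements of $K_1\otimes\R$. There is a constant $\kappa>0$ such that, for $N^{1/2}\le Y\le N^2$, every box $B\subset Y\BB$, and every set $\VV$ defined by congruences modulo an integer at most $Z_7$,
\[\sum_{t\in B\cap\VV\text{ prime}}\log\Nm(t\OO_{K_1,S})=\kappa\vol(B)\mu(\VV)+O\big(Y^{[K_1:\Q]}Z_7^{-2}\big).\]
\end{lemma}

\begin{proof}
By the Landau--Page theorem for $F$, there is a $c_0>0$ such that, for each large $Z$, the $L$-functions of the real Hecke characters of $F$ with conductor of norm at most $Z$ have at most one real zero above $1-c_0/\log Z$ between them. If such a zero exceeds $1-c_0/(2\log Z)$, increase $Z$ until equality holds. So there are arbitrarily large $Z$ for which no zero exceeds $1-c_0/(2\log Z)$. We choose $N$ so that $Z_8$ is such a value.

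Smooth the indicator function of $B$ at scale $YZ_7^{-3}$, and multiply it by that of $\VV\cap(\WW\times\prod_{v\notin S}\OO_{K_1,v}^\times)$. Summing over $K_1^\times$-translates gives a function $\Psi$ on the idele class group. The smoothed sum is the sum of $\Psi(\pi_\p^{-1})\log\Nm\p$ over degree one primes $\p$ with Frobenius $\rho$, where $\pi_\p$ is a uniformizer. Expand $\Psi$ in unitary Hecke characters $\psi$. Up to a negligible error, their conductors, their archimedean parameters and the total mass of the coefficients are all $Z_7^{O(1)}$.

By Deuring's reduction, the prime sum attached to $\psi$ is a combination of prime sums for the characters $\eta\cdot(\psi\circ\Nm)$ of the fixed field of $\rho$, where $\eta$ is a character of $\langle\rho\rangle$. As $F/\Omega$ is abelian, their $L$-functions are factors of that of $\psi\circ\Nm_{F/K_1}$. The standard zero-free region \cite[Theorems 5.13 and 5.35]{IK} and our choice of $N$ therefore save $\exp(-\LL^{1/3})$, apart from the contribution of poles. A pole occurs only when $\psi$ is a character of $\Gal(K_2/K_1)$ times a power of the norm. Since $[\,\cdot\,,K_2/K_1]\rho=1$ on $\WW$, all characters of $\Gal(K_2/K_1)$ contribute equally, and together they give the main term.
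\end{proof}

The same argument with a fixed modulus shows that, if $\BB$ has non-empty interior, then $Y\BB$ contains $\gg Y^{[K_1:\Q]}/\log Y$ prime elements for all large $Y$.

Given a type, a box $\BB$ and $Y$ as in the lemma, let $\beta$ be the function equal to $\log\Nm(t\OO_{K_1,S})$ on prime elements $t\in Y\BB$, and zero elsewhere. Now suppose that $K_1=K$, and let $z$ be $Z_3$ or $Z_6$. Call an $S$-integer \emph{$z$-rough} if it has no prime factor outside $S$ of norm at most $z$. For moduli at most $z^{1/d}$, the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} shows that $B\cap\VV\cap\WW$ contains $\kappa_z\vol(B)\mu(\VV)+O(Y^d/Z_8)$ rough elements, where $\kappa_z\asymp1/\log z$. Let $\beta^z$ be $\kappa/\kappa_z$ times the indicator function of the $z$-rough elements of $Y\BB\cap\WW$. Then, for every box $B$, every $t_0$, and every positive integer $m\le z^{1/d}$,
\begin{equation}\label{eq:major}
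\sum_{t\in B,\ t\equiv t_0\ (m)}(\beta-\beta^z)(t)\ll Y^d/Z_7.
\end{equation}

\subsection{Gowers uniformity}

We use the inverse theorem of Green and Tao \cite{GT1}, with the bounds that follow from work of Sanders \cite{San}. A proof of this version is given in \cite[Appendix A]{Leng}.

\begin{theorem}\label{thm:inverse}
Let $p$ be a large prime, and let $f\colon\Z/p\Z\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^3}\ge\eta$, where $0<\eta<1/3$. For some $R\le(2\log(1/\eta))^{O(1)}$, there are a regular Bohr set of rank at most $R$ and radius at least $e^{-R}$, a translate $B$ of it, and a locally quadratic function $\varphi\colon B\to\R/\Z$, such that $|\sum_{y\in B}f(y)e(\varphi(y))|\ge e^{-R}p$.
\end{theorem}

Here, locally quadratic means that third differences vanish whenever all eight arguments lie in $B$. Bilinear sums against such phases were estimated over $\Z$ in \cite{GT2,Leng}. The argument below is shorter because we are free to make one variable very small. We write $*$ for multiplicative convolution.

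\begin{proposition}\label{prop:U3}
Let $\gamma=\beta-\beta^{Z_3}$. For $i=1,2$, let $\alpha_i$ be the indicator function of a set of prime elements of a fixed type and of size $O(Z_i)$. Put $\Gamma=\alpha_1*\alpha_2*\gamma$. Then, for every fixed $C$,
\[\sum_{y,h_1,h_2,h_3}\ \prod_{\varepsilon\in\{0,1\}^3}\Gamma(y+\varepsilon\cdot h)\ll(Z_1Z_2Y)^{4d}\LL^{-C}.\]
\end{proposition}

\begin{proof}
Put $\gamma_2=\alpha_2*\gamma$ and $Y_2=Z_2Y$. Both $\gamma_2$ and $\Gamma$ are bounded by $\LL^{O(1)}$.

\emph{Step 1: linear phases.} We claim that, for every homomorphism $\xi\colon\OO_K\to\R/\Z$,
\begin{equation}\label{eq:fourier}
\sum_t\gamma_2(t)e(\xi(t))\ll Y_2^dZ_2^{-1/4}.
\end{equation}
This follows from Cauchy--Schwarz in the long variable, unless $|\sum_{|t|\ll Y}e(\xi((s-s')t))|\ge Y^d/Z_2$ for some $s\ne s'$ of size $O(Z_2)$. In that case, $\|\xi((s-s')e_l)\|\ll Z_2/Y$ for all $l$. So the integer $m=|\Nm(s-s')|\ll Z_2^d$ satisfies $\|\xi(me_l)\|\le Z_2^{O(1)}/Y$. For each $s''$ of size $O(Z_2)$, the function $t\mapsto e(\xi(s''t))$ is then constant up to $O(1/Z_2)$ on each residue class modulo $m$ within a box of side $Y/Z_2^{O(1)}$. Now \eqref{eq:major} gives \eqref{eq:fourier}.

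\emph{Step 2: the inverse theorem.} Call a number \emph{moderate} if it is at most $\exp((\log\LL)^{O(1)})$. Suppose that the proposition fails. Map $\OO_K$ to $\Z/p\Z$, where $p\asymp(Z_1Y_2)^d$, by a homomorphism that is a Freiman isomorphism on a box containing the support of $\Gamma$. Apply Theorem \ref{thm:inverse}, and use regularity to replace the indicator function of $B$ by a Lipschitz cutoff supported slightly inside $B$. We obtain $\Phi=\psi\,e(\varphi)$ on $\OO_K$, with $0\le\psi\le1$, such that
\begin{equation}\label{eq:corr}
\Big|\sum_{s,t}\alpha_1(s)\gamma_2(t)\Phi(st)\Big|\ge\eta(Z_1Y_2)^d,
\end{equation}
where $1/\eta$ is moderate. Write $|h|_\theta=\max_l\|\theta_l(h)\|$, where the $\theta_l$ are the $(\log\LL)^{O(1)}$ frequencies of the Bohr set. After decreasing $\eta$, we have $|\psi(y+h)-\psi(y)|\le|h|_\theta/\eta$. Moreover, when $\psi(y)\ne0$ and $|h|_\theta,|h'|_\theta\le\eta$, the second difference
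\[\varphi''(h,h')=\varphi(y+h+h')-\varphi(y+h)-\varphi(y+h')+\varphi(y)\]
is defined, is independent of $y$, and is locally bilinear.

By Cauchy--Schwarz in $t$, there are an element $s'$, and a set $\mathcal S$ of at least $\eta_1Z_1^d$ elements $s$, all of size $O(Z_1)$, such that
\begin{equation}\label{eq:pair}
\Big|\sum_{|t|\ll Y_2}\Phi(st)\overline{\Phi(s't)}\Big|\ge\eta_1Y_2^d\qquad(s\in\mathcal S).
\end{equation}
Here $\eta_1\le\eta/\LL$, and $1/\eta_1$ is moderate. Let $\eta_2$ be a large fixed power of $\eta_1$.

\emph{Step 3: the quadratic terms are nearly rational.} Apply Minkowski's second theorem to the lattice of vectors $(h,(y_{lj}))$ with $h\in\OO_K$ and real $y_{lj}\equiv\theta_l(e_jh)\pmod 1$. This gives a proper progression $P=\{\sum_in_ih_i:|n_i|\le N_i\}\subset\OO_K$, of rank $(\log\LL)^{O(1)}$, such that
\[\sum_iN_i|h_i|\le\eta_2Y_2,\qquad\sum_iN_i|e_jh_i|_\theta\le\eta_2/Z_1\ \text{ for all }j,\qquad\#P\ge Y_2^dZ_2^{-o(1)}.\]
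The last bound holds because $Z_1^{(\log\LL)^{O(1)}}=Z_2^{o(1)}$. It survives if we discard the generators with $N_i<1/\eta_2$, and we do so.

Let $|s|\ll Z_1$. As $h$ runs over $P$, the value $\psi(s(t+h))$ varies by $O(\eta_2/\eta)$. If $\psi(st)\ne0$, then $\varphi(s(t+h))$ is a quadratic polynomial in the $n_i$. Its coefficients of $n_in_j$ (for $i<j$) and of $\binom{n_i}2$ (for $i=j$) are
\[\varphi_{ij}(s)=\varphi''(sh_i,sh_j).\]
By local bilinearity, $\varphi_{ij}$ is a quadratic form in the coordinates of $s$.

Let $s\in\mathcal S$, and average \eqref{eq:pair} over shifts of $t$ by $P$. We find a quadratic polynomial with leading coefficients $\varphi_{ij}(s)-\varphi_{ij}(s')$ whose exponential has mean at least $\eta_1^2$ in absolute value on $P$. Apply Weyl's inequality to each pair of variables, with the others fixed. This gives a moderate positive integer $m_s$ such that $N_iN_j\|m_s(\varphi_{ij}(s)-\varphi_{ij}(s'))\|$ is moderate for all $i,j$.

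A non-zero polynomial of degree at most $2$ has $O(Z_1^{d-1})$ zeros of size $O(Z_1)$, so it cannot vanish on $\mathcal S$. Hence such polynomials are determined by their values at some $\binom{d+2}2$ points of $\mathcal S$. By Cramer's rule, we obtain a positive integer $m\le Z_2^{o(1)}$ such that
\[\|m\varphi_{ij}(s)\|\le Z_2^{o(1)}/(N_iN_j)\qquad\text{for all }i,j\text{ and all }|s|\ll Z_1.\]

\emph{Step 4: conclusion.} Let $P'\subset P$ be the progression with generators $2mh_i$ and lengths $N_i/Z_2^{o(1)}$, where the denominator is taken large enough to make all quadratic terms on $P'+P'$ total at most $\eta_2$. Then $\#P'\ge Y_2^dZ_2^{-o(1)}$. For each $s$ and $t$, there is a function $\lambda\colon P'\to\R/\Z$ such that
\[\Phi(s(t+h+h'))=\Phi(st)\,e(\lambda(h)+\lambda(h'))+O(\eta_2/\eta)\qquad(h,h'\in P').\]
By Parseval's identity and \eqref{eq:fourier}, the mean of $\gamma_2(t+h+h')e(\lambda(h)+\lambda(h'))$ over $h,h'\in P'$ is $O(Y_2^dZ_2^{-1/4}/\#P')$. Shifting $t$ by $h+h'$ therefore gives
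\[\sum_t\gamma_2(t)\Phi(st)\ll Y_2^d\big(\LL^{O(1)}\eta_2/\eta+Z_2^{-1/5}\big)\]
for each $s$. This contradicts \eqref{eq:corr}.
\end{proof}

\subsection{The quadratic form}\label{subsec:quadratic}

We now fix the types. Since the narrow $S$-class groups are trivial, there are totally positive $\varpi\in K$ and $\varpi'\in K'$ that generate, away from $S$, primes with Frobenius $\sigma$ and $\sigma_2$. Let $\UU$ and $\UU'$ be small compact open subgroups for $K$ and $K'$. By Artin reciprocity, \eqref{eq:rec} and \eqref{eq:sigma}, the following are types:
\begin{gather*}
(\varpi\UU,\sigma),\quad(r_S\UU,\sigma),\quad(c_S\varpi^{-2}\UU,\sigma),\quad(u_S\varpi^{-2}\UU,\sigma),\\
(\delta_S\varpi'^{-1}\UU',\sigma_1),\quad(\varpi'\UU',\sigma_2).
\end{gather*}
We take $\UU'$, and a neighborhood $\mathcal X$ of $x_S$, so small that $r$, $c$ and $u$ lie in $r_S\UU$, $c_S\UU$ and $u_S\UU$ whenever $\delta\in\delta_S\UU'$ and $x\in\mathcal X$.

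Fix a small box $\BB$ around $1\in K\otimes\R$, and a much smaller one $\BB_0$. Choose $X_\infty\in\Z$ with $X_\infty+\sqrt q$ totally positive. Let $\BB_1$ and $\BB_2$ be boxes in $K'\otimes\R$ around $X_\infty+\sqrt q$ and $1$, also much smaller than $\BB$.

Let $\beta_r$ be the function $\beta$ for the type $(r_S\UU,\sigma)$ on $N\BB$. Let $\beta'$ be the function $\beta$ for the type with Frobenius $\sigma_1$ on $(N/Z_5)\BB_1$. Let $\alpha'$ be the indicator function of the prime elements of type $(\varpi'\UU',\sigma_2)$ in $Z_5\BB_2$. Define
\[\Theta(\delta)=(\beta'*\alpha')(\delta)\,\beta_r(r(\delta)).\]
For an ideal $\dd$ of $\OO_{K,S}$, call a class $\delta_0$ modulo $\dd$ \emph{admissible} if $\delta_0$ and $r(\delta_0)$ are both invertible modulo $\dd$.

\begin{lemma}\label{lem:FI}
We have $\sum_\delta\Theta(\delta)\ge N^{2d}\LL^{-O(1)}$. If $\Nm\dd\le Z_4$, then $\Theta$ is equidistributed among the admissible classes modulo $\dd$, with relative error $O(\LL^{-C})$ for every fixed $C$.
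\end{lemma}

\begin{proof}
Put $\gamma=\beta_r-\beta_r^{Z_6}$. We first show that replacing $\beta_r$ by $\beta_r^{Z_6}$ changes the mass of a class by $O(N^{2d}Z_5^{-1/2})$. Write $\delta=\delta_1\delta_2$, with $\delta_2$ in the support of $\alpha'$. Fix both factors modulo $\dd$, at the cost of a factor $Z_4^{O(1)}$, and apply Cauchy--Schwarz in $\delta_1$. The square of the sum that remains is at most
\[\LL^{O(1)}(N/Z_5)^{2d}\sum_{\delta_2,\delta_2'}\alpha'(\delta_2)\alpha'(\delta_2')\Big|\sum_{|\delta_1|\ll N/Z_5}\gamma(r(\delta_1\delta_2))\,\gamma(r(\delta_1\delta_2'))\Big|.\]
If $\delta_2'/\delta_2\in K$, then $\delta_2$ and $\delta_2'$ generate the same prime. This leaves $O(1)$ choices of $\delta_2'$ for each $\delta_2$, and these terms contribute at most $\LL^{O(1)}N^{4d}Z_5^{-2d}$. Otherwise, the map $\delta_1\mapsto(r(\delta_1\delta_2),r(\delta_1\delta_2'))$ is injective. Its image is the set of points in a parallelepiped that lie in a lattice of index $Z_5^{O(1)}$. Cut the parallelepiped into cubes of side $N/Z_6$. Bound the boundary cubes trivially, and apply \eqref{eq:major} to the others. The inner sum is then at most $\LL^{O(1)}N^{2d}/Z_6$, which suffices.

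It remains to sum $\beta'(\delta_1)$, for fixed $\delta_2$, over those $\delta_1\equiv\delta_0/\delta_2\pmod\dd$ for which $r(\delta_1\delta_2)$ is $Z_6$-rough. The conditions at $S$ and at infinity in the definition of $\beta_r^{Z_6}$ hold automatically. For $\p\nmid\dd$, the condition $\p\mid r(\delta_1\delta_2)$ has $\mu$-probability $1/(\Nm\p-\chi(\p))$, except that the probability is $0$ if $\p$ lies below $\delta_2$. By Lemma \ref{lem:PNT}, we may apply the fundamental lemma with level $Z_7^{1/2}$. It gives an asymptotic formula with relative error $O(\LL^{-C})$. The main term does not depend on the admissible class $\delta_0$, and its sum over $\delta_2$ is at least $N^{2d}(\Nm\dd)^{-2}\LL^{-O(1)}$. Since $\Theta$ is supported on admissible classes, both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}

Let $H=\LL^{C_0}$, where $C_0$ is a large constant. Let $x$ run over the $S$-integers in $H\BB_0\cap\mathcal X$; there are $\asymp H^d$ of them. For $i=1,2$, let $\alpha_i$ be the indicator function of the prime elements of type $(\varpi\UU,\sigma)$ in $Z_i\BB_0$. Let $\beta_c$ and $\beta_u$ be the functions $\beta$ for the types $(c_S\varpi^{-2}\UU,\sigma)$ and $(u_S\varpi^{-2}\UU,\sigma)$ and the box $\BB$, with $Y=3HN/(Z_1Z_2)$ and $Y=H^3N/(Z_1Z_2)$ respectively. Put
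\[f_c=\alpha_1*\alpha_2*\beta_c,\qquad f_u=\alpha_1*\alpha_2*\beta_u,\]
and define $f_c^\sharp$ and $f_u^\sharp$ in the same way from $\beta_c^{Z_3}$ and $\beta_u^{Z_3}$. By \eqref{eq:factor}, it is enough to show that
\[\mathcal N(f_c,f_u)=\sum_x\sum_\delta\Theta(\delta)\,f_c(c_x(\delta))\,f_u(u_x(\delta))\]
is positive for all large $N$ allowed by Lemma \ref{lem:PNT}. This follows, on taking $C_0$ large, from the two estimates
\begin{align}
\mathcal N(f_c^\sharp,f_u^\sharp)&\ge H^dN^{2d}\LL^{-O(1)},\label{eq:main}\\
|\mathcal N(f_c,f_u)-\mathcal N(f_c^\sharp,f_u^\sharp)|&\le H^{d/2}N^{2d}\LL^{O(1)},\label{eq:error}
\end{align}
in which the exponents of $\LL$ do not depend on $C_0$.

\emph{Proof of \eqref{eq:main}.} Fix $x$, and fix $s_i,s_i'$ in the support of $\alpha_i$ for $i=1,2$, generating four distinct primes. We bound from below the $\Theta$-mass of those $\delta$ for which $c_x(\delta)/(s_1s_2)$ and $u_x(\delta)/(s_1's_2')$ are $Z_3$-rough $S$-integers. These quotients automatically satisfy the required conditions at $S$ and at infinity, by the choices in Section \ref{subsec:quadratic}.

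The four primes are inert in $K'$, and are too large to divide $x(3x^2+q)$. At each of them, the required valuations therefore hold on a proportion $\asymp1/\Nm\p$ of the admissible classes modulo $\p^2$. At any other $\p\notin S$, the forms $c_x$ and $u_x$ are non-zero modulo $\p$, because $6q$ is a unit. On admissible classes, $X/r$ is uniformly distributed over at least $\Nm\p-2$ values. So $\p$ divides $c_xu_x$ on a proportion at most $2/(\Nm\p-2)\le1/3$ of them.

By Lemma \ref{lem:FI}, we may apply a lower bound sieve of level $Z_3^{O(1)}$. It shows that the mass is at least $N^{2d}(Z_1Z_2)^{-2d}\LL^{-O(1)}$. There are at least $(Z_1Z_2)^{2d}\LL^{-O(1)}$ choices of the $s_i$ and $s_i'$, and \eqref{eq:main} follows.

\emph{Proof of \eqref{eq:error}.} The difference is $\mathcal N(f_c-f_c^\sharp,f_u)+\mathcal N(f_c^\sharp,f_u-f_u^\sharp)$. So consider $\mathcal N(f,f')$, where $f$ and $f'$ are bounded by $\LL^{O(1)}$, and one of them is a function $\Gamma$ as in Proposition \ref{prop:U3}. By Cauchy--Schwarz,
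\[\mathcal N(f,f')^2\le\LL^{O(1)}N^{2d}\sum_{x,x'}\Big|\sum_{|\delta|\ll N}f(c_x(\delta))\,f'(u_x(\delta))\,f(c_{x'}(\delta))\,f'(u_{x'}(\delta))\Big|.\]
The slopes of $c_x$ and $u_x$ are non-constant rational functions of $x$, and they differ when $x\ne0$. Hence the four forms are pairwise independent over $K$, except for $O(H^d)$ pairs $(x,x')$. We bound the exceptional terms trivially.

For the other terms, work in $(\Z/p\Z)^d$, for a prime $p\asymp H^4N$. Any two of the forms define an isomorphism $(\Z/p\Z)^{2d}\to(\Z/p\Z)^{2d}$, since their determinant is non-zero and of size $H^{O(1)}$. Expand the cutoff $|\delta|\ll N$ in additive characters, at a cost of $\LL^{O(1)}$. Each character is the product of characters in any two of the forms, so it can be absorbed into two factors other than a chosen copy of $\Gamma$. The generalized von Neumann inequality (three applications of Cauchy--Schwarz) now bounds the inner sum by $p^{2d}\LL^{O(1)}\|\Gamma\|_{U^3((\Z/p\Z)^d)}$. By Proposition \ref{prop:U3}, this is $O(N^{2d}\LL^{-C})$ for every $C$. This proves \eqref{eq:error}, and the theorem. \qed

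\section{Proofs of the main theorems}\label{sec:proof}

\subsection{The curves}

With $a$, $b$ and $D$ as in \eqref{eq:abD}, the curve $E_0\colon y^2+axy+by=x^3$ has discriminant $b^3D$, and the point $(0,0)$ has order $3$. Let
\[E\colon qy^2=4x^3+(ax+b)^2\]
be its quadratic twist by $q$, and let $\phi\colon E\to E'$ be the twist of the quotient by $\langle(0,0)\rangle$. Then $\phi$ has kernel $\F_3(\chi)$. Moreover, direct substitution shows that
\begin{equation}\label{eq:point}
\big(-\delta\bar\delta,\ \delta\bar\delta(\delta-\bar\delta)/\sqrt q\big)\in E(K).
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $v$ be a prime at which $a$ and $b$ are integral.
\begin{enumerate}
\item If $bD$ is a unit and $\chi$ is unramified at $v$, then $E$ has good reduction and $\phi$ is \'etale.
\item If $a$ is a unit and $v(b)>0$, then $\phi$ is a Tate isogeny over $K_v(\sqrt q)$. If $\chi$ is trivial at $v$, its depth is $v(b)$.
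\item If $3b$ is a unit, $v(D)>0$, and $\chi\omega$ is trivial at $v$, then $\widehat\phi$ is a Tate isogeny of depth $v(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the point $(0,0)$ has non-zero reduction. In (2), $E_0$ reduces to the split nodal curve $y(y+ax)=x^3$, and $(0,0)$ reduces to the node. So this point does not lie in the subgroup $\mu_3$ of the Tate curve. In (3), the invariant $c_4=a(D+3b)$ is a unit, so the reduction is multiplicative. The point $(0,0)$ has smooth reduction, so it generates the $3$-torsion of the torus. Hence $E_0$ is the twist of a Tate curve by $\omega$, and $E$ is a Tate curve with $E[\phi]=\mu_3$.
\end{proof}

\subsection{Local points}

Choose distinct primes $\ell_3,\dots,\ell_{n+k}\notin S_0\cup\Sigma$ with Frobenius elements $\sigma_3,\dots,\sigma_{n+k}$, and let $S=S_0\cup\Sigma\cup\{\ell_3,\dots,\ell_{n+k}\}$.

\begin{lemma}\label{lem:local}
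There are local points $(\delta_v,c_v)_{v\in S}$ satisfying the hypotheses of Theorem \ref{thm:analytic}, such that for all $(\delta,c)$ close to them, conditions \textup{(a)--(d)} of Proposition \ref{prop:criterion} hold at the primes in $S$, and $E$ has Kodaira type \textup{IV} at $v_1$ and $v_2$.
\end{lemma}

\begin{proof}
Write $3\cdot\#G=\nu m$, where $\nu$ is a power of $3$ and $3\nmid m$. Let $\pi$ denote a uniformizer at the prime under discussion. We first make the following choices, always with $\delta_v\ne\bar\delta_v$.

\begin{itemize}
\item \emph{$v\in T$, or $v$ ramified in $K'$.} Take $\delta_v=\frac12+(\pi^{-j}\sqrt q)^\nu$ and $c_v=\pi^{3j\nu}$, with $j$ large. Then $a$ and $D$ are close to $1$, and $b$ is close to $0$. Each of $\delta_v$, $c_v$ and $D_v$ is a $\nu$-th power.

\item \emph{$v\in S_1\setminus T$.} If $v\nmid3$, take $\delta_v$ to be a unit with unit trace, and $c_v=-\Tr\delta_v$. If $v\mid3$, take $\delta_v$ close to $1$, and $c_v=-1$. In both cases, $\delta_v$, $c_v$ and $D_v$ are units.

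\item \emph{$v\in\{v_1,v_2\}$.} Take $\delta_v=\pi+\sqrt q$ and $c_v=-2\pi$. Then $a=0$ and $v(b)=1$, which gives type IV.

\item \emph{$v\in\Sigma$.} Take $\delta_v=1+\pi+\pi y\sqrt q$ and $c_v=1-2\pi$, with $y$ a unit. Then
\[D_v=27\pi^2\big(3+2\pi+qy^2(1-2\pi)\big).\]
As $-3q$ is a square in $K_v$, we can make $v(D_v)$ any integer greater than $2$. We take $v(D_v)=\nu m$.

\item \emph{$v=\ell_i$.} This prime splits in $K'$ as $\mathfrak l\bar{\mathfrak l}$, with Frobenius elements $(\lambda_i,g_i)$ and $(-\lambda_i,g_i)$. Take $c_v=1$, and let $\delta_v$ have positive valuations $j$ and $j'$ at $\mathfrak l$ and $\bar{\mathfrak l}$, with $\nu m\mid j+j'$. We require $j-j'\equiv1\pmod3$ if $i\le n$, and $j-j'\equiv0\pmod3$ if $i>n$.
\end{itemize}
By Lemma \ref{lem:reduction}, the conditions on the reduction hold near these points.

It remains to arrange \eqref{eq:rec}. The first two equations lie in $G^{\mathrm{ab}}$, and the third lies in
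\[\Gal(F/K')^{\mathrm{ab}}=(U^G)^*\times G^{\mathrm{ab}}.\]
The primes in the first item contribute $\nu$-th powers. Those in the second contribute elements of inertia groups of $F/K$, which have order prime to $3$. The primes $v_1$ and $v_2$ contribute nothing, as they split in $\tL$ and $\delta_v$ is a unit. Neither do the primes in $\Sigma$: they are unramified in $\tL$ and tame in $F$, with $\delta_v\equiv1$ and $\#G\mid v(D_v)$. Finally, $\ell_i$ contributes $\lambda_i$ to the factor $(U^G)^*$ if $i\le n$, and contributes nothing else. Since $g_1=g_2=1$, it follows from \eqref{eq:lambda} that the three left-hand sides in \eqref{eq:rec} are elements of $G^{\mathrm{ab}}$ of order prime to $3$.

Lift their inverses to elements $h_1,h_2,h_3\in G$ of order prime to $3$. Each element of $G$ occurs at least four times among $g_1,\dots,g_n$. So there are distinct $i,i'\in\{3,\dots,n\}$ with $g_i=h_1$ and $g_{i'}=h_3$, and there is a $j\le n$ with $g_j=h_2$. Make three changes, writing $\delta_v$ as a pair at split primes:
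\begin{itemize}
\item at $\ell_i$, take $\delta_v=(\pi^{m^2},1)$ and $c_v=\pi$;
\item at $p_j$, take $v(D_v)=\nu m+1$;
\item at $\ell_{i'}$, take $\delta_v=(\pi,1)$ and $c_v=1$.
\end{itemize}
We have $m^2\equiv1\pmod3$ and $h_1^m=1$. So these changes multiply the three left-hand sides by $h_1$, $h_2$ and $h_3$ respectively, and \eqref{eq:rec} now holds. At the three primes we still have Tate isogenies, and they are deep because the Frobenius elements in $G$ have order prime to $3$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:analytic} to the points of Lemma \ref{lem:local}, and let $E$ be the resulting curve. Let $\ell_1$ and $\ell_2$ be the primes of $K$ below the two prime factors of $\delta\OO_{K',S}$. They split in $K'$, so they are not silent and do not divide $cD$. At each of them, $b$ has valuation $1$ and $a$ is a unit. So $\phi$ is a Tate isogeny there, and it is deep because $g_1=g_2=1$. Every other prime outside $S$ is silent, or does not divide $bD$. Proposition \ref{prop:criterion} now gives $\rk E(L)=\rk E(K)$.

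Next, $E(\tL)$ is torsion-free. It has no $3$-torsion, because both composition factors of $E[3]$ restrict to the non-trivial character $\chi$ over $\tL$. For any other prime number $l$, one of $v_1,v_2$ has residue characteristic different from $l$. That prime splits completely in $\tL$, and $E$ has type IV there, so $E(\tL)[l]=0$.

Hence the point \eqref{eq:point} has infinite order. If $P\in E(L)$, then a non-zero multiple of $P$ lies in $E(K)$. So $gP-P$ is torsion for every $g\in G$, and therefore $P\in E(K)$. Finally, $E$ has multiplicative reduction at $\ell_1$, which can be taken arbitrarily large. Thus infinitely many $j$-invariants occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}]
Here $\tL=L(\zeta_3)$, and $G$ is solvable. If no ramification index is divisible by $3$, then (R) is vacuous. If $[L:K]$ is odd, then $\tL_w$ contains at most one quadratic extension of $K_v$. Since $K_v$ has at least three, (R) holds.
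\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sn}]
The Galois group of $L/K$ has a transitive subgroup with cyclic Sylow $3$-subgroups. We may take the group generated by an $n$-cycle, except for $A_n$ with $n$ even, where we take $A_n\cap(C_2\wr C_{n/2})$. Its preimage in $G$ satisfies (ii).

Suppose that the ramification index of $v$ in $\tL$ is divisible by $3$. Then some prime of $L$ above $v$ has ramification index at least $3$. Since the discriminant has valuation at most $2$ at $v$, this index equals $3$, the ramification is tame, and no other prime of $L$ above $v$ ramifies. So $v\nmid3$, and $v$ has ramification index exactly $3$ in $\tL$. A uniformizer of $K_v$ is then not a square in $\tL_w$, and (R) holds.
\end{proof}

\begin{thebibliography}{ABHS}

\bibitem[ABHS]{ABHS} L. Alp\"oge, M. Bhargava, W. Ho and A. Shnidman, \emph{Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field}, Invent. Math. \textbf{243} (2026), 1129--1139.

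\bibitem[Den]{Denef} J. Denef, \emph{Diophantine sets over algebraic integer rings II}, Trans. Amer. Math. Soc. \textbf{257} (1980).

\bibitem[FR]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. \textbf{52} (2004).

\bibitem[FI]{FI} \'E. Fouvry and H. Iwaniec, \emph{Gaussian primes}, Acta Arith. \textbf{79} (1997).

\bibitem[GS]{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem[GT1]{GT1} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. \textbf{51} (2008).

\bibitem[GT2]{GT2} B. Green and T. Tao, \emph{Quadratic uniformity of the M\"obius function}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem[IQS]{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017).

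\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[KP]{KP} P. Koymans and C. Pagano, \emph{Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.

\bibitem[Lan]{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem[Len]{Leng} J. Leng, \emph{Improved quadratic Gowers uniformity for the M\"obius function}, arXiv:2212.09635.

\bibitem[Mai]{Mai} H. Maier, \emph{Chains of large gaps between consecutive primes}, Adv. Math. \textbf{39} (1981).

\bibitem[MR1]{MR10} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

\bibitem[MR2]{MR18} B. Mazur and K. Rubin, \emph{Diophantine stability}, with an appendix by M. Larsen, Amer. J. Math. \textbf{140} (2018).

\bibitem[MRS]{MRS} B. Mazur, K. Rubin and A. Silverberg, \emph{Twisting commutative algebraic groups}, J. Algebra \textbf{314} (2007).

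\bibitem[Mit]{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Jpn. J. Math. \textbf{26} (1956).

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Poo]{Poonen} B. Poonen, \emph{Using elliptic curves of rank one towards the undecidability of Hilbert's tenth problem over rings of algebraic integers}, Algorithmic Number Theory (ANTS-V), Springer, 2002, 33--42.

\bibitem[San]{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012).

\bibitem[Shl]{Shl} A. Shlapentokh, \emph{Elliptic curves retaining their rank in finite extensions and Hilbert's tenth problem for rings of algebraic numbers}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem[SW]{SW} A. Shnidman and A. Weiss, \emph{Rank growth of elliptic curves over $N$-th root extensions}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023).

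\bibitem[SS]{SS} A. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023).

\bibitem[Smi]{Smith} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, J. Amer. Math. Soc. \textbf{39} (2026).

\bibitem[Zyw]{Zyw} D. Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.

\end{thebibliography}

\end{document}
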